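\documentclass[12pt]{article}
\usepackage[a4paper, margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{parskip}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\LL}{\mathbb L}
\newcommand{\E}{\mathbb E}

\begin{document}
\title{On partial ovoids in polar spaces of high rank\\ over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the exponent of the largest partial ovoids in orthogonal and Hermitian polar spaces of odd order, up to an error that tends to zero as the rank grows. For the elliptic quadric $Q^-(2n+1,q)$ the exponent is $n+o(1)$, whereas the earlier upper bounds over large prime fields have order $q^{n+1}$. We also prove that ovoids do not exist once the rank exceeds a fixed power of $\log q$. Over prime fields, the earlier threshold was of order $\sqrt q$.
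\end{abstract}

\section{Introduction}
Ovoids of finite classical polar spaces have been studied for more than forty years, partly because of their links with translation planes, two-graphs and codes. Thas \cite{Th81} showed that many polar spaces have no ovoid, which raises the question of how large a partial ovoid can be. An affine form of this question asks for the largest subset of $\F_q^d$ in which no two points are at distance zero. We begin with the definitions and the known results.

Let $q$ be an odd prime power and let $\LL$ be $\F_q$ or $\F_{q^2}$. Let $V$ be a finite vector space over $\LL$ with a non-degenerate form $h$, linear in its first variable. The form is symmetric bilinear if $\LL=\F_q$ and Hermitian if $\LL=\F_{q^2}$. We put
$$D=\dim_{\F_q}V,\qquad \lambda=|V|^{1/2}=q^{D/2}.$$
We call a set $A\subset V\setminus\{0\}$ \emph{ovoidal} if
$$h(a,a)=0\quad\mbox{and}\quad h(a,b)\ne0\qquad\mbox{for all}~~a,b\in A,~a\ne b.$$
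No two elements of such a set are proportional. It stays ovoidal if we pass to a subset, or multiply each element by its own non-zero scalar. The projective points spanned by an ovoidal set form a \emph{partial ovoid}, and we write $\alpha(V)$ for the largest size of one.

A partial ovoid has at most one point in each maximal totally isotropic subspace, and it is an \emph{ovoid} if it has exactly one. Double counting shows that $\alpha(V)$ is at most the \emph{ovoid number} in the table below, with equality if and only if an ovoid exists.
\begin{center}
\begin{tabular}{l|c|c|c}
polar space & $D$ & ovoid number & $\lambda/q$\\ \hline
$Q^+(2n+1,q)$ & $2n+2$ & $q^n+1$ & $q^n$\\
$Q(2n,q)$ & $2n+1$ & $q^n+1$ & $q^{n-1/2}$\\
$Q^-(2n+1,q)$ & $2n+2$ & $q^{n+1}+1$ & $q^n$\\
$H(2n+1,q^2)$ & $4n+4$ & $q^{2n+1}+1$ & $q^{2n+1}$\\
$H(2n,q^2)$ & $4n+2$ & $q^{2n+1}+1$ & $q^{2n}$
\end{tabular}
\end{center}

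Let $\chi$ be the canonical additive character of $\LL$. By orthogonality, the matrix $(\chi(h(x,y)))_{x,y\in V}$ is $\lambda$ times a unitary matrix. The additive energy of $A\subset V$ is
$$E(A)=|\{(a,b,c,d)\in A^4: a+b=c+d\}|.$$
The letter $C$ denotes an absolute constant which may change from line to line, and $X\lessapprox Y$ means $X\le q^CY$. Since $q\ge3$, this notation absorbs numerical constants.

There are no ovoids in $Q^-(2n+1,q)$ or $H(2n,q^2)$ for $n\ge2$ \cite{Th81}, or in $Q(2n,q)$ for $n\ge4$ \cite{GM97}. The known upper bounds for partial ovoids come either from counting or from $p$-ranks. The following two are representative.

\begin{proposition}\label{known}
Let $q=p^e$ with $p$ prime.
\begin{enumerate}
\item {\rm(De Beule, Klein, Metsch and Storme \cite{DKMS1})} For $n\ge2$, a partial ovoid of $Q^-(2n+1,q)$ has at most $2+\frac{(q^n-1)(q^2+q+2)}{2(q+1)}$ points.
\item {\rm(Blokhuis and Moorhouse \cite{BM95})} If $V$ is orthogonal, then
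$$\alpha(V)\le\left(\binom{p+D-2}{D-1}-\binom{p+D-4}{D-1}\right)^e+1.$$
\end{enumerate}
\end{proposition}

The first bound is about half the ovoid number, and it is still the one quoted in the recent paper \cite{SV26}. The counting bounds for $Q(2n,q)$ and $H(2n,q^2)$ in \cite{DKMS1,DKMS2} are asymptotic to the ovoid number. The second bound has a Hermitian analogue \cite{Mo96} and was refined in \cite{AS11}. These $p$-rank bounds are very strong in small characteristic, but they improve on the ovoid number only when the rank is at least of order $\sqrt p$. Thus, to our knowledge, no bound of smaller order than the ovoid number was known in any fixed rank over large prime fields. Two problems remain.

\begin{problem}\label{prob}
\begin{enumerate}
\item Find the exponent of $q$ in the size of the largest partial ovoids of $Q^-(2n+1,q)$, $Q(2n,q)$ and $H(2n,q^2)$. In particular, is it that of the ovoid number?
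\item For which $n$ do $Q^+(2n+1,q)$ and $H(2n+1,q^2)$ have ovoids?
\end{enumerate}
\end{problem}

\subsection*{The results of this article}
Our main theorem answers the first problem asymptotically in the rank. The answer does not depend on the type of the form.

\begin{theorem}\label{Main1}
For every $\varepsilon>0$ there is $D_0=D_0(\varepsilon)$ such that, for every odd prime power $q$ and every $V$ as above with $D\ge D_0$,
$$\alpha(V)\le q^{\frac D2-1+\varepsilon}.$$
The exponent $\frac D2-1$ cannot be lowered: if $q\equiv3 \pmod 8$ is prime and $D\ge6$, then $\alpha(V)\ge(q/D)^{\frac D2-1}$.
\end{theorem}

In high rank, the bounds $q^{n+1}$, $q^n$ and $q^{2n+1}$ for the three spaces in Problem \ref{prob}(1) therefore drop to $q^{n+\varepsilon}$, $q^{n-1/2+\varepsilon}$ and $q^{2n+\varepsilon}$.

To see the affine consequence, write $\|x\|=x_1^2+\cdots+x_d^2$ on $\F_q^d$. The vectors $(x,1,\|x\|/2)$ and $(y,1,\|y\|/2)$ have inner product $-\|x-y\|/2$ for the form $x\cdot x'-uv'-vu'$. Hence, for $d\ge D_0$, every $G\subset\F_q^d$ with $|G|>q^{d/2+\varepsilon}$ contains two distinct points at distance zero.

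Our starting point is an idea of Iosevich, Koh, Lee, Pham and Shen \cite{IKLPS}. Let $d=4k+2$ and $q\equiv3\pmod4$, let $S_0=\{x:\|x\|=0\}$, and let $\nu(0)$ count the pairs in $G$ at distance zero. Their computation gives
$$\nu(0)=q^{-1}|G|^2-q^{-d/2}\sum_{x\in S_0}|\widehat{1_G}(x)|^2+q^{(d-2)/2}|G|.$$
They use the sign of the middle term and the inequality $\nu(0)\ge0$ to obtain a sharp restriction estimate for $S_0$. If $G$ has no zero distances, then $\nu(0)=|G|$, so the middle term has to cancel the main term. With Plancherel's theorem this gives only $|G|\le q^{(d+2)/2}+q$.

We use the cancellation to obtain structure instead. It forces an ovoidal set to correlate, on the Fourier side, with some of its own dilates. The right-angle bound for additive energy on spheres, used in \cite{IKLPS} following Rudnev \cite{Ru18}, shows that there are many such dilates when the size is well above $\lambda/q$. These dilates generate a large subfield, and the subfield produces an orthogonal pair.

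The first step of this argument also gives progress on the second problem.

\begin{theorem}\label{Main2}
For every $\eta>0$ there is $C_\eta$ such that, if $\kappa\ge1$ and $D\ge C_\eta(\kappa\log q)^{3+\eta}$, then
$$\alpha(V)<q^{\frac D2-\kappa}.$$
In particular, $Q^+(2n+1,q)$ and $H(2n+1,q^2)$ have no ovoids when $n\ge C_\eta(\log q)^{3+\eta}$.
\end{theorem}

Over a prime field $\F_p$, this replaces the threshold of order $\sqrt p$ in \cite{BM95,Mo96} by a power of $\log p$. The passage from a biased inner product to a Freiman-type theorem is the approximate duality method of Ben-Sasson and Ron-Zewi \cite{BZ15}. Bhowmick, Dvir and Lovett \cite{BDL14} applied it to matching vector families, and theirs is the closest earlier argument known to us.

Several questions stay open. The constant $D_0$ is effective but large, so we obtain nothing for $Q^-(5,q)$. We do not remove the $\varepsilon$ in fixed rank, we do not treat symplectic spaces, and we do not exclude ovoids in a rank independent of $q$.

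\section{The exponent of partial ovoids in high rank (Theorem \ref{Main1})}
We need three standard facts about finite non-empty subsets of an abelian group (see \cite{Ruz89} and \cite[Chapters 2 and 6]{TV06}). The first two are the Pl\"unnecke--Ruzsa inequalities
\begin{equation}\label{PR}
|B_1+\cdots+B_k|\le\frac{|T+B_1|\cdots|T+B_k|}{|T|^{k-1}},\qquad |T-T|\le\frac{|T+T|^2}{|T|}.
\end{equation}
The third is the Balog--Szemer\'edi--Gowers theorem: if $K\ge2$ and $E(A)\ge|A|^3/K$, then there is $P\subset A$ with $|P|\ge K^{-C}|A|$ and $|P+P|\le K^C|P|$.

\subsection{Counting orthogonal pairs}
For non-empty $Y,P\subset V$, define
$$\beta(Y,P)=\max_{u,v}\frac1{|Y||P|}\Big|\sum_{y\in Y}\sum_{x\in P}u(y)v(x)\chi(h(y,x))\Big|,$$
where $u$ and $v$ range over complex functions of modulus at most $1$. For an ovoidal set $A$ we put
$$\beta_\mu=\beta(\mu A,A)\quad(\mu\in\LL^*),\qquad M(A)=\Big\{\mu\in\LL^*:\beta_\mu\ge\frac1{4q^2}\Big\}.$$
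The next lemma is the source of the factor $1/q$ in Theorem \ref{Main1}.

\begin{lemma}\label{count}
Let $A$ be ovoidal with $|A|\ge q^4$. Then $M(A)$ is non-empty, and
$$|A|\le768\,|M(A)|^5\,\frac\lambda q.$$
\end{lemma}

\begin{proof}
Write $M=M(A)$, and let $\nu(0)$ count the pairs $(a,b)\in A^2$ with $h(a,b)=0$. Then
$$|\LL|\,\nu(0)=|A|^2+\sum_{\mu\in\LL^*}\sum_{a,b\in A}\chi(h(\mu a,b)).$$
Since $\nu(0)=|A|$ and $|\LL|\le|A|/2$, the last sum is at most $-|A|^2/2$. Hence $\sum_{\mu}\beta_\mu\ge1/2$. The elements outside $M$ contribute at most $1/4$, so
\begin{equation}\label{mass}
\sum_{\mu\in M}\beta_\mu\ge\frac14.
\end{equation}
In particular, $M$ is non-empty.

Let $\rho$ be the distribution of $a-a'$, where $a$ and $a'$ are independent and uniform in $A$. Two applications of the Cauchy--Schwarz inequality remove the weights in the definition of $\beta_\mu$. Together with the unitarity noted in the introduction, they give
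\begin{equation}\label{Elow}
\beta_\mu^4\le\sum_{v,w\in V}\rho(v)\rho(w)\chi(h(\mu v,w))\le\lambda\|\rho\|_2^2=\frac{\lambda E(A)}{|A|^4}.
\end{equation}

We now bound $E(A)$ from above. The form $B=\mathrm{Tr}_{\LL/\F_q}h$ is symmetric and $\F_q$-bilinear, and $B(a,a)=0$ on $A$. For $a,b,c\in A$ we therefore have
$$B(a+b-c,a+b-c)=2B(a-c,b-c).$$
So $a+b-c\in A$ implies $B(a-c,b-c)=0$, and
$$E(A)\le\frac1q\sum_{\theta\in\F_q}\sum_{c\in A}\sum_{a,b\in A}\chi\big(\theta h(a-c,b-c)\big).$$
For fixed $c$ and $\theta\ne0$, the inner sum has modulus at most $\beta_\theta|A|^2$. It follows that
\begin{equation}\label{Eup}
E(A)\le\frac{|A|^3}q\Big(1+|M|+\frac14\Big)\le\frac{3|M||A|^3}q.
\end{equation}
By \eqref{Elow} and \eqref{Eup}, $\beta_\mu^4\le3|M|\lambda/(q|A|)$ for all $\mu$. Then \eqref{mass} gives $4^{-4}\le3|M|^5\lambda/(q|A|)$, as claimed.
\end{proof}

\subsection{Representatives with small doubling}
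\begin{lemma}\label{piece}
Let $\kappa\ge1$, and let $A$ be ovoidal with $|A|\ge\max(q^4,q^{-\kappa}\lambda)$. Then there is $P\subset A$ with $|P|\ge q^{-C\kappa}|A|$ and $|P+P|\le q^{C\kappa}|P|$.
\end{lemma}

\begin{proof}
Take $\mu\in M(A)$, so that $\beta_\mu\ge q^{-4}$. By \eqref{Elow}, $E(A)\ge q^{-16-\kappa}|A|^3$. Now apply the Balog--Szemer\'edi--Gowers theorem.
\end{proof}

Lemma \ref{piece} loses a power of $q$, which is too much for Theorem \ref{Main1}. We recover the loss by rescaling the other elements of $A$. The tool is the following lemma: two sets which correlate with the same set of small doubling must overlap after a translation.

\begin{lemma}\label{dual}
For non-empty $Y,Y',P\subset V$, there is $x\in V$ such that
$$|Y\cap(x+Y')|\ge\beta(Y,P)^2\beta(Y',P)^2\,\frac{|Y||Y'||P|^2}{\lambda^2|P-P|}.$$
\end{lemma}

\begin{proof}
Let $g(x)=\sum_{y\in Y}u(y)\chi(h(y,x))$, where $u$ attains the maximum defining $\beta(Y,P)$. By Cauchy--Schwarz, $\sum_{x\in P}|g(x)|^2\ge\beta(Y,P)^2|Y|^2|P|$. Define $g'$ from $Y'$ in the same way.

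Let $N$ count the solutions of $y_1+y_1'=y_2+y_2'$ with $y_i\in Y$ and $y_i'\in Y'$. For each $w\in V$, Plancherel's theorem gives $\sum_{x\in V}|g(x)g'(x+w)|^2\le\lambda^2N$. Summing over $w\in P-P$, we get
$$\sum_{x\in P}|g(x)|^2\sum_{x'\in P}|g'(x')|^2\le|P-P|\,\lambda^2N.$$
Finally, $N=\sum_x|Y\cap(x+Y')|^2\le|Y||Y'|\max_x|Y\cap(x+Y')|$.
\end{proof}

\begin{lemma}\label{hull}
Let $D\ge C$, and let $A_0$ be ovoidal with $\lambda/q\le|A_0|\le\lambda$. Then there is an ovoidal set $A$ with
$$|A_0|/2\le|A|\le|A_0|\qquad\mbox{and}\qquad|A+A|\lessapprox|A|.$$
\end{lemma}

\begin{proof}
Take $P\subset A_0$ from Lemma \ref{piece} with $\kappa=1$. After discarding at most four fifths of $P$, we may assume that $|P|\le|A_0|/4$. Then $|P|\gtrapprox\lambda$, and $|P\pm P|\lessapprox\lambda$ by \eqref{PR}. Since $D$ is large, $|P|\ge q^4$. By Lemma \ref{count} we can choose $\mu\in M(P)$. Put $S=\mu P$, so that $\beta(S,P)\gtrapprox1$.

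Let $y\in A_0\setminus P$. Since $h(y,a)\ne0$ for all $a\in P$,
$$\sum_{\theta\in\LL^*}\sum_{a\in P}\chi(h(\theta y,a))=-|P|.$$
So for some $\theta_y\in\LL^*$ the inner sum has modulus at least $q^{-2}|P|$. The set
$$A_1=\{\theta_yy:y\in A_0\setminus P\}$$
is ovoidal and has at least $3|A_0|/4$ elements. Every non-empty $Y\subset A_1$ satisfies $\beta(Y,P)\ge q^{-2}$.

If $Y\subset A_1$ and $|Y|\ge|A_0|/4$, then Lemma \ref{dual} gives a translate of $S$ containing $\gtrapprox\lambda$ points of $Y$. Starting from $A_1$, we remove such intersections until fewer than $|A_0|/4$ points remain. This takes $\lessapprox1$ steps. The removed points form an ovoidal set $A$ with $|A|\ge|A_0|/2$, and $A\subset\Lambda+S$ for a set $\Lambda$ with $|\Lambda|\lessapprox1$. Hence $|A+A|\le|\Lambda|^2|P+P|\lessapprox|A|$.
\end{proof}

\subsection{Subspaces in sumsets of invariant sets}
We next find a dense part of an affine subspace inside a sumset. The density will not depend on the dimension of the subspace, which is essential. The proof combines the sampling argument of Croot and Sisask \cite{CS10} with a pigeonhole argument in the spirit of Sanders \cite{Sa10}. We write $kZ$ for the $k$-fold sumset of $Z$ when $k=3,4$.

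\begin{lemma}\label{period}
Let $\K$ be a subfield of $\F_q$ and let $j\ge1$. Suppose that $Z\subset V$ satisfies $\theta Z=Z$ for all $\theta\in\K^*$, and that
$$|Z+Z|\le K|Z|,\qquad|Z|\ge2q^jK^{2^j+1}.$$
Then there are a $j$-dimensional $\K$-subspace $W$ and $x\in V$ with $|3Z\cap(x+W)|\ge|W|/(2K)$.
\end{lemma}

\begin{proof}
All norms and inner products are taken with counting measure. Let $S=Z+Z$ and $\psi(x)=\E_{z\in Z}1_S(x+z)$. Then $0\le\psi\le1$, and $\psi=1$ on $Z$. Moreover, $\psi$ is $\K^*$-invariant and supported on $S-Z=3Z$.

Put $N_k=\sum_x\psi(x)^k$ and $\sigma=K^{-1/(j+1)}$. We have $N_1=|S|\le K|Z|$, and $N_k\ge|Z|$ for all $k$. So there is $k\in\{1,2,4,\ldots,2^j\}$ with $N_{2k}\ge\sigma N_k$. Let $\phi=\psi^k$, so that $\|\phi\|_1=N_k$ and $\|\phi\|_2^2=N_{2k}$.

{\bf Step 1: almost periods.} For $\mathbf z\in Z^k$, let $g_{\mathbf z}(x)=\prod_{i=1}^k1_S(x+z_i)$. Then
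$$\E_{\mathbf z}\|g_{\mathbf z}\|_2^2=N_k,\qquad\E_{\mathbf z}\langle g_{\mathbf z},\phi\rangle=N_{2k}.$$
Call two elements of $Z^k$ equivalent if they differ by a vector $(t,\ldots,t)$. For inequivalent $\mathbf z$, the sets $\{\mathbf z+(t,\ldots,t):t\in Z\}$ are disjoint subsets of $S^k$. So there are at most $K^k|Z|^{k-1}$ classes.

Choose $\mathbf z$ uniformly in $Z^k$, and then $\mathbf z'$ uniformly in the class of $\mathbf z$. Let $\omega$ be the distribution of the vector $t$ with $\mathbf z'-\mathbf z=(t,\ldots,t)$. The mean of the reciprocal of the class size is the number of classes divided by $|Z|^k$. Hence
\begin{equation}\label{flat}
\|\omega\|_\infty\le K^k/|Z|.
\end{equation}
On a class $\{\mathbf z_0+(t,\ldots,t):t\in T\}$, the functions $g_{\mathbf z}$ are the translates $g_{\mathbf z_0}(\cdot+t)$. So the mean of $\langle g_{\mathbf z},\phi\rangle$ over this class is at most
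$$\|g_{\mathbf z_0}\|_2\,\big\|\E_{t\in T}\phi(\cdot-t)\big\|_2=\|g_{\mathbf z_0}\|_2\Big(\E_{t,t'\in T}\langle\phi,\phi(\cdot+t-t')\rangle\Big)^{1/2}.$$
We average over the classes, weighted by their sizes, and apply Cauchy--Schwarz. This gives
\begin{equation}\label{ap}
\E_{t\sim\omega}\langle\phi,\phi(\cdot+t)\rangle\ge N_{2k}^2/N_k\ge\sigma\|\phi\|_2^2.
\end{equation}

{\bf Step 2: from periods to subspaces.} For a $\K$-subspace $W$, let $\Pi_W$ be the orthogonal projection which averages over the cosets of $W$. Since $\phi$ is $\K^*$-invariant, $\langle\phi,\phi(\cdot+\theta t)\rangle$ is the same for all $\theta\in\K^*$, and it is largest at $\theta=0$. So \eqref{ap} shows that the positive semidefinite operator $\Pi=\E_{t\sim\omega}\Pi_{\K t}$ satisfies $\langle\phi,\Pi\phi\rangle\ge\sigma\|\phi\|_2^2$.

Let $W$ be the $\K$-span of $j$ independent samples from $\omega$. Then $\E\,\Pi_W=\Pi^j$. By the spectral theorem and Jensen's inequality,
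$$\E\langle\phi,\Pi_W\phi\rangle\ge\sigma^j\|\phi\|_2^2.$$
By \eqref{flat}, the probability that $\dim_\K W<j$ is at most $q^jK^k/|Z|\le1/(2K)\le\sigma^j/2$. So some $W$ of dimension $j$ satisfies
$$\langle\phi,\Pi_W\phi\rangle\ge\frac{\sigma^j}2\|\phi\|_2^2\ge\frac1{2K}\|\phi\|_1.$$
Thus $\Pi_W\phi(x)\ge1/(2K)$ for some $x$. Since $\phi\le1_{3Z}$, the lemma follows.
\end{proof}

\subsection{Proof of the upper bound in Theorem \ref{Main1}}
We use two more lemmas. Both are of a familiar kind, and their proofs are in the Appendix. For non-empty $A\subset V$ and $t\ge0$, write
$$R_t=\{\theta\in\LL:|A+\theta A|\le q^t|A|\}.$$

\begin{lemma}\label{field}
Let $\delta>0$. If $1\in R_{t}$ and $|R_{t}|\ge q^\delta$, then there is a subfield $\K\subset\F_q$ with $|\K|\ge q^{\delta/2}$ and $\K\subset R_{t'}$, where $t'$ depends only on $t$ and $\delta$.
\end{lemma}

\begin{lemma}\label{iso}
Let $\K$ be a subfield of $\F_q$, and let $e=[\F_q:\K]$.
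\begin{enumerate}
\item Every $\K$-subspace of $V$ of dimension at least $(2e+1)s$ contains an $s$-dimensional $\K$-subspace $U$ with $h(U,U)=0$.
\item A coset of such a subspace $U$ contains at most $q^2$ elements of any ovoidal set.
\end{enumerate}
\end{lemma}

We may assume that $\varepsilon\le1/2$. Suppose that $D$ is large in terms of $\varepsilon$ and that $\alpha(V)>q^{\varepsilon-1}\lambda$. Take an ovoidal set of size $\lceil q^{\varepsilon-1}\lambda\rceil$ and apply Lemma \ref{hull}. We obtain an ovoidal set $A$ with
$$\tfrac12q^{\varepsilon-1}\lambda\le|A|\le\lambda,\qquad|A\pm A|\lessapprox|A|.$$
Put $M=M(A)$. By Lemma \ref{count},
\begin{equation}\label{many}
q^\varepsilon\le1536\,|M|^5\le\max(2,|M|)^{16}.
\end{equation}

Let $\mu,\mu'\in M$. Lemma \ref{dual}, with $P=A$, gives a set $T=\mu A\cap(x+\mu'A)$ with $|T|\gtrapprox|A|$. By \eqref{PR},
$$|\mu A+\mu'A|\le\frac{|T+\mu A||T+\mu'A|}{|T|}\le\frac{|A+A|^2}{|T|}\lessapprox|A|.$$
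So for an absolute constant $t_0$, the set $R_{t_0}$ contains $0$, $1$ and $\mu^{-1}M$. By \eqref{many}, $|R_{t_0}|\ge q^{\varepsilon/16}$. Lemma \ref{field} now gives a subfield $\K\subset\F_q$ such that
$$|\K|\ge q^{\varepsilon/32},\qquad\K\subset R_t,$$
where $t$ depends only on $\varepsilon$. In particular, $e=[\F_q:\K]\le32/\varepsilon$.

Let $Z=\bigcup_{\theta\in\K}\theta A$ and $K=q^{t+2}$. The set $Z$ is $\K^*$-invariant, and
$$|A|\le|Z|\le q|A|,\qquad|Z+Z|\le\sum_{\theta,\theta'\in\K}|\theta A+\theta'A|\le K|Z|.$$
Choose integers $s>32(5t+14)/\varepsilon$ and $j\ge(64/\varepsilon+1)s$ which depend only on $\varepsilon$. Since $|Z|\ge q^{D/2-2}$, Lemma \ref{period} applies once $D\ge D_0(\varepsilon)$. It gives a $j$-dimensional $\K$-subspace $W$ such that $3Z$ has density at least $1/(2K)$ in some coset of $W$.

By Lemma \ref{iso}(1), $W$ contains an $s$-dimensional $\K$-subspace $U$ with $h(U,U)=0$. By averaging, some coset of $U$ contains a set $Y\subset3Z$ with $|Y|\ge|U|/(2K)$. By Lemma \ref{iso}(2), each element of $A+Y$ has at most $q^2$ representations as a sum. Using \eqref{PR} again, we find
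$$\frac{|A||U|}{2Kq^2}\le|A+Y|\le|4Z|\le K^4|Z|\le qK^4|A|.$$
Therefore $q^{\varepsilon s/32}\le|U|\le2q^3K^5\le q^{5t+14}$. This contradicts the choice of $s$. $\hfill\square$

\subsection{Sharpness of Theorem \ref{Main1}}
The examples come from integer points in a box, and we claim no novelty for the idea. Positive definite lattices were used for ovoids in \cite{CKW88}, and for matching vector families in \cite{YGK12}.

Let $q=p\equiv3\pmod8$ be prime, so that $-1$ and $2$ are non-squares. Let $I$ be the set of integers in $[0,\sqrt{p/D})$. Then $|I|\ge\sqrt{p/D}$.

In the orthogonal case, put $d=D-2$. In suitable coordinates $(x,u,v)$, the form is $h_0(x,x')-uv'-vu'$, where
$$h_0(x,x')=x_1x_1'+\cdots+x_{d-1}x_{d-1}'+cx_dx_d',\qquad c\in\{1,2\}.$$
For $x\in I^d$, let $a_x=(x,1,h_0(x,x)/2)$. Then $-2h(a_x,a_y)=h_0(x-y,x-y)$. For $x\ne y$, this is the residue of an integer strictly between $0$ and $p$. So the vectors $a_x$ form an ovoidal set of size at least $(p/D)^{D/2-1}$.

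In the Hermitian case, write $\LL=\F_p(i)$ with $i^2=-1$, and put $d=D/2-2$. We may take the form to be $x\cdot\overline{x'}-u\overline{v'}-v\overline{u'}$. For $x\in(I+iI)^d$ and $r\in\F_p$, let
$$a_{x,r}=\big(x,\,1,\,x\cdot\overline x/2+ir\big).$$
The trace of $h(a_{x,r},a_{y,r'})$ is $-(x-y)\cdot\overline{(x-y)}$, which is non-zero for $x\ne y$ as before. Also $h(a_{x,r},a_{x,r'})=i(r'-r)$. So these vectors form an ovoidal set of size at least $p(p/D)^{D/2-2}\ge(p/D)^{D/2-1}$. This finishes the proof of Theorem \ref{Main1}. $\hfill\square$

\section{Non-existence of ovoids (Theorem \ref{Main2})}
Here we replace Lemmas \ref{period} and \ref{field} by a Freiman-type theorem. A \emph{centred convex coset progression of dimension $m$} in an abelian group is a set $H+\varphi(\mathbb Z^m\cap\Omega)$. In this expression $H$ is a subgroup, $\varphi$ is a homomorphism from $\mathbb Z^m$ to the group, and $\Omega\subset\mathbb R^m$ is a symmetric convex body.

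\begin{theorem}[Sanders and Konyagin; see {\cite[Theorem 1.4]{Sa13}}]\label{FR}
For every $\eta>0$ there is $C'_\eta$ with the following property. Let $P$ be a finite non-empty subset of an abelian group with $|P+P|\le K|P|$, and put $r=C'_\eta(\log2K)^{3+\eta}$. Then $P$ is covered by at most $2^r$ translates of a centred convex coset progression of dimension at most $r$ and size at most $2^r|P|$.
\end{theorem}

\paragraph{Proof of Theorem \ref{Main2}.}
Write $q=p^e$, and suppose that $A$ is ovoidal with $|A|\ge q^{-\kappa}\lambda$. We must show that $D=O_\eta((\kappa\log q)^{3+\eta})$, so we may assume that $D\ge2\kappa+8$. Lemma \ref{piece} gives $P\subset A$ with
$$|P|\ge q^{D/2-C\kappa},\qquad|P+P|\le q^{C\kappa}|P|.$$
Theorem \ref{FR} applies with $r=O_\eta((\kappa\log q)^{3+\eta})$.

The group $V$ has exponent $p$. So the progression lies in the $\F_p$-subspace $W=H+\varphi(\mathbb Z^m)$, and
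$$|W|\le p^r|H|\le(2p)^r|P|.$$
Some coset of $W$ contains at least $2^{-r}|P|$ points of $P$. Hence $P$ has density at least $(4p)^{-r}\ge p^{-3r}$ in this coset, and
$$\dim_{\F_p}W\ge e(D/2-C\kappa)-r.$$

By Lemma \ref{iso}(1), $W$ contains an $\F_p$-subspace $U$ with $h(U,U)=0$ and
$$\dim_{\F_p}U\ge\frac{\dim_{\F_p}W}{3e}-1.$$
By averaging, $P$ has density at least $p^{-3r}$ in some coset of $U$. Lemma \ref{iso}(2) then gives $|U|\le q^2p^{3r}$, that is, $\dim_{\F_p}U\le2e+3r$. Comparing these inequalities, we obtain $D=O(\kappa+e+r)$. Since $e\le\log q$, this is the required bound.

Every ovoid number exceeds $\lambda/q$, so the last assertion is the case $\kappa=1$. $\hfill\square$

\section{Appendix}
We prove the two lemmas that were postponed. The first uses the quotient set argument of sum-product theory, as in \cite{BKT04} and \cite[Section 2.8]{TV06}.

\paragraph{Proof of Lemma \ref{field}.}
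Put $\ell(\theta)=\log_q(|A+\theta A|/|A|)$. Then $\ell(0)=0$, and $\ell(\theta^{-1})=\ell(\theta)$ for $\theta\ne0$. Applying \eqref{PR} with $T=\theta A$ and with $T=A$, we get
$$\ell(\theta\theta')\le\ell(\theta)+\ell(\theta'),\qquad\ell(\theta+\theta')\le\ell(1)+\ell(\theta)+\ell(\theta'),\qquad\ell(-1)\le2\ell(1).$$
Hence, for $s\ge t$, all sums, differences, products and quotients of two elements of $R_s$ lie in $R_{5s}$.

Fix $s\ge t$, and let
$$F=\Big\{\frac{a-b}{c-d}:a,b,c,d\in R_s,\ c\ne d\Big\}.$$
Since $0,1\in R_s$, we have $R_s\subset F\subset R_{25s}$. If $F$ is closed under addition and multiplication, then it is a subfield of $\LL$. Otherwise there is $\xi\in R_{125s}\setminus F$. The map $(a,b)\mapsto a+\xi b$ is then injective on $R_s^2$, so $|R_{3125s}|\ge|R_s|^2$.

Start with $s=t$ and repeat. Since $|\LL|\le q^2$, the second alternative can occur at most $\log_2(2/\delta)$ times. We therefore reach a subfield $F\subset R_{t'}$ with $|F|\ge q^\delta$. The field $\K=F\cap\F_q$ has index at most $2$ in $F$, so $|\K|\ge q^{\delta/2}$. $\hfill\square$

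\paragraph{Proof of Lemma \ref{iso}.}
Let $W$ be the given subspace. Suppose that $U_i\subset W$ has dimension $i<s$ and satisfies $h(U_i,U_i)=0$. Orthogonality to one vector imposes at most $2e$ linear conditions over $\K$. So the vectors of $W$ orthogonal to $U_i$ form a subspace of dimension at least $(2e+1)s-2ei$, and this subspace contains $U_i$. A complement of $U_i$ in it has dimension at least $(2e+1)(s-i)>2e$.

The value $h(w,w)$ lies in $\F_q$, so $h(w,w)=0$ is a system of $e$ homogeneous quadratic equations over $\K$. By the Chevalley--Warning theorem, it has a non-zero solution $w$ in the complement. Taking $U_{i+1}=U_i+\K w$ proves the first statement by induction.

For the second statement, let $a=x+u$ and $b=x+u'$ be distinct elements of an ovoidal set, with $u,u'\in U$. Then
$$0\ne h(a,b)=h(a,b-a)=h(x,u')-h(x,u).$$
So the map $u\mapsto h(x,u)$ takes distinct values in $\LL$ on these elements, and there are at most $|\LL|\le q^2$ of them. $\hfill\square$

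\end{document}
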